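\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\W}{\mathcal W}
\newcommand{\V}{\mathcal V}
\newcommand{\U}{\mathcal U}
\newcommand{\OO}{\mathcal O}
\newcommand{\Sm}{\mathcal S^-}
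\newcommand{\Sst}{\mathcal S^{\mathrm{std}}}
\newcommand{\E}{\mathsf E}
\newcommand{\ep}{\varepsilon}

\title[Transfer and relative characters in rank one]{Transfer and relative character identities for all spherical varieties of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a split affine homogeneous spherical variety with dual group $\SL_2$ or $\PGL_2$, over any local field of characteristic $0$. We prove that Sakellaridis' transfer operator carries Bessel distributions to the relative characters in the Plancherel formula of $X$. For $\Spin_9\backslash F_4$ over a $p$-adic field this is a theorem of Le and Wang. We also compare the resulting representations with the predicted functorial lifts, and we prove the fundamental lemma for the full Hecke algebra in all types and all residue characteristics.
\end{abstract}

\maketitle
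\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The relative Langlands program in rank one}

Let $F$ be a local field of characteristic $0$. To a spherical variety $X=H\backslash G$ over $F$, Sakellaridis and Venkatesh \cite{SV} attach a split group $G_X$ and a map $G_X^\vee\times\SL_2\to G^\vee$. They predict that $L^2(X)$ is the direct integral of the corresponding lifts of the tempered generic representations of $G_X$, taken against the Plancherel measure $\mu$ of $G_X$. The first test is the case $G_X=\PGL_2$ or $\SL_2$. Up to the centre, the split affine homogeneous varieties of this kind form the eight families listed in Section \ref{ss:var}.

For each of them, Sakellaridis \cite{S21} constructed an isomorphism $\T$ from a space of Kuznetsov orbital integrals on $G_X$ onto the space of orbital integrals for $X\times X/G$. It is given by one or two Fourier transforms. He proposed that $\T$ is the operator of functoriality. Locally this asks for two things:
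\begin{itemize}
\item[(a)] $\T$ should match the Bessel distribution $\B_\sigma$ of a tempered generic representation $\sigma$ with the relative character that occurs at $\sigma$ in the Plancherel formula of $X$;
\item[(b)] $\T$ should satisfy the fundamental lemma for the full spherical Hecke algebra.
\end{itemize}

Sakellaridis proved both for the types $A_1$ and $D_2$, and noted that type $A_n$ follows by unfolding. Gan and Gomez \cite{GGo} had decomposed $L^2(X)$ abstractly, for almost all the families, by theta correspondences. Gan and Wan \cite{GW} used the Weil representation to obtain (a) for hyperboloids, with $\mathrm{Mp}_2$ in place of $\PGL_2$ in type $B_n$. They work over $p$-adic fields and refer to Wan's thesis for the archimedean case. Le and Wang \cite{LW} proved (a) for $\Spin_9\backslash F_4$ over a $p$-adic field, using the minimal representation of $E_7$ and the results of Karasiewicz and Savin \cite{KS}. Over $\mathbb R$ and $\mathbb C$, Frahm and Labriet \cite{FL} decomposed the relevant minimal representations, starting from the known Plancherel formulas of symmetric spaces.

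In this paper we prove (a) and (b) for all eight families, with no restriction on $F$ in (a) or on the residue characteristic in (b). Let $\xi:X\times X\to\mathbb A^1$ be the quotient map, and put
\[
\B^X_\sigma(\Phi_1,\Phi_2)=\B_\sigma\big(\T^{-1}\xi_*(\Phi_1\otimes\overline{\Phi_2})\big),\qquad \Phi_1,\Phi_2\in C_c^\infty(X).
\]
Our main result (Theorem \ref{thm:main}) says that, for every tempered generic $\sigma$, the form $\B_\sigma^X$ is the relative character of a nonzero unitary representation $\pi_\sigma$ of $G$ of finite length, and that
\[
\langle\Phi_1,\Phi_2\rangle=\int\B^X_\sigma(\Phi_1,\Phi_2)\,d\mu(\sigma),\qquad
L^2(X)\cong\int^\oplus\pi_\sigma\,d\mu(\sigma).
\]
To our knowledge, the cases not covered by earlier work include $C_n$, $G_2$ and $B_3''$ over every $F$, and $F_4$ over $\mathbb R$ and $\mathbb C$.

As in \cite{GW,LW}, the transfer comes from a representation of $G_X\times G$ on functions on a cone containing $X$. This idea goes back to Howe and to Savin \cite{Sa}. Our formula for the Weyl element is the one found over $p$-adic fields by Gurevich and Kazhdan \cite{GK} for quadric cones and by Gan and Gurevich \cite{GGu} for $E_7$; see \cite{KM} for real quadric cones. We do not assume these results, or the existence of a minimal representation. We write the cone in the Siegel domain coordinates of hyperbolic geometry. After one partial Fourier transform, the formula becomes the product of a M\"obius transformation and a Weil representation, over any local field (Theorem \ref{thm:rep}). The Plancherel formula is then read off from matrix coefficients, in the spirit of \cite{S17}.

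\subsection{Functoriality and relative cuspidality}

We also compare $\pi_\sigma$ with the predicted lift. For principal series, $\pi_\sigma$ is a summand of the expected degenerate principal series (Proposition \ref{prop:ps}). Over $\mathbb R$ it always has the expected infinitesimal character (Proposition \ref{prop:real}). Theorem \ref{thm:lift} treats all $p$-adic discrete series. In particular, if $\sigma$ is a supercuspidal representation of $\PGL_2$, then $\pi_\sigma$ contains a representation with the predicted Langlands parameter. For supercuspidal $\sigma$ we show moreover that $\pi_\sigma$ is realised on compactly supported functions, and that it is irreducible with at most finitely many exceptions (Proposition \ref{prop:padic}). We do not prove irreducibility for every $\sigma$, and we make no claim about Arthur packets beyond these statements.

\subsection{The fundamental lemma}

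The fundamental lemma for the unit element was announced by Johnstone and Krishna (see \cite{S21}). Li \cite{Li} proved (b) for the classical families in odd residue characteristic, explained how the unit element is obtained in the other families, and stated (b) in general as a conjecture. Theorem \ref{thm:FL} proves this conjecture.

\subsection{Organization of this paper}

Section \ref{sec:pre} fixes notation and states the results that we quote. Section \ref{sec:cone} constructs the representation on the cone, and Section \ref{sec:rci} proves the main theorem. Section \ref{sec:lift} treats the $p$-adic discrete series, and Section \ref{sec:FL} the fundamental lemma.

\section{Preliminaries}\label{sec:pre}

We identify varieties with their sets of $F$-points. Fix a nontrivial character $\psi$ of $F$. The field $F$ and all quadratic spaces carry the self-dual measures, and $d^\times a=da/|a|$.

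\subsection{The varieties and their cones}\label{ss:var}

Following \cite{S21}, we divide the varieties into type T (left) and type G (right):
\[
\begin{array}{c|c|c}
 &X&(d,m)\\ \hline
A_n&\GL_n\backslash\PGL_{n+1}&(2,n)\\
B_n&\SO_{2n}\backslash\SO_{2n+1}&(2n,1)\\
C_n&\Sp_2\times\Sp_{2n-2}\backslash\Sp_{2n}&(4,n-1)\\
F_4&\Spin_9\backslash F_4&(8,2)\\
G_2&\SL_3\backslash G_2&(6,1)
\end{array}
\qquad
\begin{array}{c|c|c}
 &X&e\\ \hline
D_n&\SO_{2n-1}\backslash\SO_{2n}&2n\\
D_4''&\Spin_7\backslash\Spin_8&8\\
B_3''&G_2\backslash\Spin_7&8
\end{array}
\]
In type T we have $G_X=\PGL_2$, and we put
\[
\ep=1,\qquad e=\tfrac12d(m+1),\qquad s_1=\tfrac12(e-1),\qquad s_2=s_1+1-\tfrac d2 .
\]
Then $s_2\ge\frac12$, with equality exactly when $m=1$. The $L$-value of $X$ is $L_X=L(s_1,\mathrm{std})L(s_2,\mathrm{std})$. In type G we have $G_X=\SL_2$, $e\geq4$ and $L_X=L(\frac e2-1,\mathrm{Ad})$, and we put $\ep=2$.

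In type G, let $(V,Q)$ be a split quadratic space of dimension $e$, with polar form $\xi$, and let $\Omega=V\smallsetminus0$. The spin groups act on $V$ by a spin representation. The rational forms indexed in \cite{S21} by square classes are obtained by rescaling $Q$.

In type T, let $(C,\Nm)$ be a split quadratic space of dimension $d$, with polar form $(\ ,\ )$ and a vector $1$ of norm $1$. Put $\tr c=(c,1)$ and $\bar c=\tr c-c$. If $m\ge2$, we take $C$ to be a composition algebra. If $m=1$, we only multiply inside the commutative algebras $F[c]$, where $c^2=(\tr c)c-\Nm c$. Let $J$ be the split Jordan algebra of Hermitian matrices of size $m+1$ over $C$, taken relative to the form $\Gamma=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)\oplus(-1_{m-1})$. Its trace $Q(\omega)$ and trace form $\xi(\omega,\omega')$ are the scalar parts of the traces of $\Gamma\omega$ and $\Gamma\omega\Gamma\omega'$. The group $G$ acts on $J$ by automorphisms, and irreducibly on $J_0=\ker Q$.

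Let $\Omega\subset J$ be the cone of elements of rank one, and let $\Omega^\circ$ be the open set on which the first diagonal entry $r$ is nonzero. The points of $\Omega^\circ$ are $\omega=r\,uu^*$ with $u=(1,c,v)^t$, where $c\in C$ and $v\in Y:=C^{m-1}$. In the coordinates $(r,c,v)$,
\begin{equation}\label{eq:chart}
Q(\omega)=r(\tr c-\Nm v),\qquad
\xi(\omega,\omega')=rr'\Nm(\bar c+c'-\bar v\cdot v'),
\end{equation}
where $\Nm v=\sum\Nm v_i$ and $\bar v\cdot v'=\sum\bar v_iv_i'$. The verification uses associativity only inside traces of triple products, so it applies to the octonions. The $G$-translates of $r$ span the dual of $J_0$, and $G(F)$ is Zariski dense in $G$. Hence any two points of $\Omega$ lie in a common translate of $\Omega^\circ$.

In both types $Q:\Omega\to F$ is a submersion, homogeneous of degree $\ep$, and $X=Q^{-1}(1)$. The restriction of $\xi$ to $X\times X$ is the quotient map, normalised as in \cite{S21}. Put $\Omega_0=Q^{-1}(0)$. Then $\Omega_0/F^\times=G/P$, where $P$ is the parabolic subgroup $P(X)$. For a character $\chi$ of $F^\times$, let $I_P(\chi)$ be the degenerate principal series of functions on $\Omega_0$ with
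\[
f(a\omega)=\chi(a)|a|^{(\ep-e)/2}f(\omega).
\]
We fix a norm on $V$ or $J$ with $\|a\omega\|=|a|\|\omega\|$.

\subsection{Measures}\label{ss:meas}

Let $d\omega$ be the self-dual measure in type G, and $d\omega=|r|^ed^\times r\,dc\,dv$ in type T. Define $dx$ on $X$ by $d\omega=|a|^ed^\times a\,dx$, for $\omega=ax$ with $a$ near $1$.

In type T this gives $dx=|\tr c-\Nm v|^{-e}dc\,dv$, and this measure is $G$-invariant. Indeed, an invariant volume form differs from $dc\,dv$ by a unit on the chart, hence by a constant times a power of $\tr c-\Nm v$. The automorphisms $(r,c,v)\mapsto(t^{-2}r,t^2c,tv)$ determine the power. Thus $d\omega$ is an invariant smooth measure on all of $\Omega$. By \eqref{eq:chart}, $dx$ is self-dual for the quadratic term of $\xi(x,\cdot)$ at $x$.

In $G_X$ put $n(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ and $w=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. Put $t(a)=\diag(a,1)$ in type T and $t(a)=\diag(a,a^{-1})$ in type G. Let $N$ and $T$ be the groups of the $n(b)$ and the $t(a)$. We use the Haar measure
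\[
dg=|\ep|^2|z|^{-\ep}\,db\,db'\,d^\times z,\qquad g=n(-b')t(z)wn(b),
\]
and $\mu$ is the corresponding Plancherel measure.

\subsection{The transfer operator}

For $W$ on $G_X$ with $W(n(b)g)=\psi(b)W(g)$, put
\[
O_W(z)=\int_FW(t(z)wn(b))\psi(-b)\,db .
\]
Let $\Sst$ be the space of the $O_W$ with $W$ Schwartz modulo $N$. Let $\Sm$ be the space of functions on $F^\times$ which agree with elements of $\Sst$ away from $0$, and which near $0$ have the form
\[
C_1(z)|z|^{s_1+1/2}+C_2(z)|z|^{s_2+1/2}\quad\text{(type T)},\qquad C_1(z)|z|^{e/2}\quad\text{(type G)},
\]
with $C_i$ smooth. When $|z|^{s_1-s_2}$ is smooth, the first term in type T is multiplied by $\log|z|$. Stationary phase at infinity shows that every $O\in\Sm$ satisfies
\begin{equation}\label{eq:Obound}
O(z)\ll\min(|z|^{3\ep/4},|z|^{\ep/4}).
\end{equation}
Our function $O$ corresponds to the measure $O(1/\zeta)|\zeta|^\ep d^\times\zeta$ of \cite{S21}. For a measure $\varphi$ on $F$, put $\hat\varphi(y)=\int\psi(y\xi)\,d\varphi(\xi)$. Undoing the Fourier transforms in \cite[Theorem 1.3.1]{S21} gives the following statement.

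\begin{thm}[Sakellaridis]\label{thm:S}
The operator $\T$ is a topological isomorphism from $\Sm$ onto the space of push-forwards under $\xi$ of Schwartz measures on $X\times X$. Its inverse is
\begin{equation}\label{eq:Tinv}
\T^{-1}\varphi(z)=
\begin{cases}
|z|^{s_2+1/2}\displaystyle\int_F|u|^{-d/2}\hat\varphi(1/u)\psi(zu)\,du&\text{in type T},\\[2mm]
|z|^{e/2}\hat\varphi(-z)&\text{in type G}.
\end{cases}
\end{equation}
The integral is the Fourier transform of a square-integrable function.
\end{thm}

We write $O(\Phi_1,\Phi_2)=\T^{-1}\xi_*(\Phi_1\otimes\overline{\Phi_2}\,dx\,dx')$.

\subsection{Bessel functions}

Fix a relatively compact open neighbourhood $\U$ of $1$ in $F^\times$, on whose closure $a\mapsto a^\ep$ is injective. For a function $O$ on $F^\times$ and $\phi,\phi'\in C_c^\infty(\U)$, define a function of $g=n(-b')t(z)wn(b)$ by
\[
\kappa(O;\phi,\phi')(g)=\iint O(zaa')\,\phi(a)\psi(ba^\ep)\,\overline{\phi'(a')\psi(b'a'^\ep)}\,d^\times a\,d^\times a' .
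\]
Put $\langle O,O'\rangle=\int O\,\overline{O'}\,|z|^{-\ep}d^\times z$. Parseval's formula in $b$ and $b'$ gives
\begin{equation}\label{eq:pars}
\int_{G_X}\kappa(O;\phi_1,\phi_2)\overline{\kappa(O';\phi_3,\phi_4)}\,dg=\langle O,O'\rangle\,\langle\phi_1,\phi_3\rangle\,\overline{\langle\phi_2,\phi_4\rangle}.
\end{equation}

Let $\sigma$ be tempered and $\psi$-generic. Its Kirillov model gives an isometry $\phi\mapsto\phi_\sigma$ from $L^2(\U,d^\times a)$ onto the spectral subspace of $N$ for the characters $\psi(a^\ep\,\cdot)$, $a\in\U$. For non-generic representations this subspace is zero. There is a smooth function $j_\sigma\neq0$ on $F^\times$, the Bessel function, such that
\begin{equation}\label{eq:kernel}
\langle\sigma(g)\phi_\sigma,\phi'_\sigma\rangle=\kappa(j_\sigma;\phi,\phi')(g),\qquad
j_\sigma(z)\ll\min(|z|^{\ep/3},|z|^{\ep/4}).
\end{equation}
We put $\B_\sigma(O)=\langle O,j_\sigma\rangle$, which converges absolutely for $O\in\Sm$. On $\Sst$ this is the Bessel distribution: up to the normalisation of the Whittaker functions $W_v$,
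\begin{equation}\label{eq:bessel}
\B_\sigma(O_W)=\sum_{v\in\mathrm{ONB}(\sigma)}\langle W,W_v\rangle\,W_v(1).
\end{equation}
For these facts see \cite{So,Ba} in the $p$-adic case and \cite{BM,Qi,CQ} in the archimedean case. For $\SL_2$ they follow by restriction from $\GL_2$. We put $\B_\sigma=0$ if $\sigma$ is not $\psi$-generic, and in all cases
\[
\B_\sigma^X(\Phi_1,\Phi_2)=\B_\sigma(O(\Phi_1,\Phi_2)).
\]

\section{The Fourier transform on the cone}\label{sec:cone}

Let $f\in C_c^\infty(\Omega)$. In type G put $\W f(\omega)=\int f(\omega')\psi(-\xi(\omega,\omega'))\,d\omega'$. In type T put
\[
g_f(\omega,u)=|u|^{-d/2}\int_\Omega f(\omega')\psi\big(\xi(\omega,\omega')/u\big)\,d\omega',\qquad
\W f(\omega)=\int_Fg_f(\omega,u)\psi(u)\,du .
\]
For $d=2$ the last integral is the value at $1$ of a Fourier transform in the sense of distributions. It is clear that $\W$ commutes with $G$.

\begin{lem}\label{lem:decay}
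The function $\W f$ is well defined and smooth on $\Omega$. For every $A>0$,
\begin{equation}\label{eq:decay}
|\W f(\omega)|\le C_A(f)\,\|\omega\|^{3\ep/4-e/2}(1+\|\omega\|)^{-A},
\end{equation}
where $C_A$ is a continuous seminorm. If $F$ is $p$-adic, then $\W f$ has bounded support. If in addition $X$ is of type T, then near $0$ the function $\W f$ is homogeneous of degree $1-\frac d2$, up to adding a constant (for $d>2$) or a multiple of $\log\|\omega\|$ (for $d=2$).
\end{lem}

\begin{proof}
Type G is clear, since $e\ge4$. In type T, suppose first that $\omega$ and the support of $f$ lie in $\Omega^\circ$. As $\Nm$ is split, we have
\[
\psi(t\Nm y)=|t|^{-d/2}\int_C\psi\big((\eta,y)-\Nm(\eta)/t\big)\,d\eta
\]
as distributions in $y$. Put $f^\flat(r,\eta,v)=\int f(r,c,v)\psi((\eta,c))\,dc$. Then \eqref{eq:chart} gives
\begin{equation}\label{eq:g}
g_f(\omega,u)=\int|rr'|^{-d/2}\,\psi\Big(-\frac{u\Nm\eta}{rr'}+(\bar\eta,c)-(v\eta,v')\Big)f^\flat(r',\eta,v')\,|r'|^ed^\times r'\,d\eta\,dv'.
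\end{equation}
This is smooth in $(\omega,u)$, also at $u=0$. By translation and a partition of unity, $g_f$ is smooth on $\Omega\times F$ for every $f$. By its definition, $|u|^{d/2}g_f(\omega,u)$ is a smooth function of $(\omega,1/u)$, with value $\int f$ at $1/u=0$. Finally
\[
\W f(a\omega)=|a|^{1-d/2}\int_Fg_f(\omega,u)\psi(au)\,du .
\]
Let $\omega$ range over a compact set. The last Fourier transform is then smooth for $a\ne0$ and rapidly decreasing, with bounded support if $F$ is $p$-adic. Near $a=0$ it is bounded if $d>2$, and $O(\log|a|)$ if $d=2$. Since $1-\frac d2>\frac34-\frac e2$, this proves \eqref{eq:decay}. If $F$ is $p$-adic, then $g_f(\omega,u)=|u|^{-d/2}\int f$ for large $u$, which gives the last assertion.
\end{proof}

\begin{thm}\label{thm:rep}
There is a unitary representation $\Pi$ of $G_X$ on $L^2(\Omega)$, commuting with $G$, such that
\[
\Pi(n(b))f=\psi(bQ)f,\qquad \Pi(t(a))f(\omega)=|a|^{e/2}f(a\omega),\qquad \Pi(w)f=\W f
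\]
for $f\in C_c^\infty(\Omega)$.
\end{thm}

\begin{proof}
In type G this is the Weil representation. In type T put $k=\dim Y$, so that $e=d+k/2$. The map
\[
f\mapsto\tilde f(r,\tau,v)=\int_Cf(r,c,v)\psi(r(\tau,c))\,dc
\]
is unitary from $L^2(\Omega)$ onto $L^2(|r|^{e+d}d^\times r\,d\tau\,dv)$. We define two actions of $\SL_2(F)$ on the target.

For $g=\left(\begin{smallmatrix}\alpha&\beta\\\gamma&\delta\end{smallmatrix}\right)$ put $j=\alpha+\gamma\tau$ and
\[
R_1(g)\tilde f(r,\tau,v)=|\Nm j|^{d/2}\,\tilde f\big(r\Nm j,\ (\beta+\delta\tau)j^{-1},\ vj^{-1}\big).
\]
This is a representation, because $j$ is a cocycle with values in $F[\tau]$, and $Y$ is an $F[\tau]$-module by alternativity. It is unitary, because the Jacobians in $\tau$ and $v$ are $|\Nm j|^{-d}$ and $|\Nm j|^{-k/2}$.

Let $R_2$ act in the variable $v$ by the Weil representation of the split quadratic form $-r\Nm v$. Thus $n(b)$ acts by $\psi(-br\Nm v)$, and $w$ acts with kernel $|r|^{k/2}\psi(r(v,v'))$. The substitution in $R_1$ preserves $r\Nm v$, so $R_1$ and $R_2$ commute. Hence $\Pi=R_1R_2$ is a unitary representation of $\SL_2(F)$.

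By inspection $n(b)$ acts as stated, and $\diag(a,a^{-1})$ acts by $f\mapsto|a|^ef(a^2\,\cdot)$. Moreover
\begin{equation}\label{eq:mixed}
\widetilde{\Pi(w)f}(r,\tau,v)=|r|^{k/2}|\Nm\tau|^{d/2}\int_Y\psi(r(v,v''))\,\tilde f(r\Nm\tau,-\tau^{-1},v''\tau^{-1})\,dv''.
\end{equation}
Now let $f\in C_c^\infty(\Omega^\circ)$. In \eqref{eq:g}, replace the variable $r'$ by $\Nm(\eta)/rr'$ and apply Fourier inversion in $u$. This gives
\[
\W f(r,c,v)=\int|\Nm\eta|^{-d/2}|r'|^e\,\psi\big((\bar\eta,c)-(v\eta,v')\big)f^\flat(r',\eta,v')\,d\eta\,dv',\qquad r'=\frac{\Nm\eta}{r}.
\]
Substitute $\eta=-r\bar\tau$ and $v'=v''\tau^{-1}$. The result is that $\widetilde{\W f}$ equals the right side of \eqref{eq:mixed}. So $\Pi(w)=\W$ on $C_c^\infty(\Omega^\circ)$.

For $h\in G$, it follows that $\Pi(w)h=h\Pi(w)$ on $C_c^\infty(\Omega^\circ\cap h^{-1}\Omega^\circ)$, which is dense in $L^2(\Omega)$. So $\Pi$ commutes with $G$, and $\Pi(w)=\W$ on all of $C_c^\infty(\Omega)$ by a partition of unity. Finally, the stated operators $\Pi(t(a))$ satisfy
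\[
\Pi(t(a))\W=\W\,\Pi(t(a^{-1})),\qquad \Pi(t(a))\Pi(n(b))=\Pi(n(ab))\Pi(t(a)).
\]
They therefore extend $\Pi$ to $\GL_2(F)$, and the centre acts trivially.
\end{proof}

\section{Relative character identity and Plancherel formula}\label{sec:rci}

\subsection{The spectral measure}

Fix $\phi\in C_c^\infty(\U)$ of norm $1$, and write $\kappa_O=\kappa(O;\phi,\phi)$. For $\Phi\in L^2(X)$, let $[\Phi]\in L^2(\Omega)$ be the function supported on $\U X$ with $[\Phi](ax)=|a|^{-e/2}\phi(a)\Phi(x)$.

\begin{lem}\label{lem:coef}
Let $\Phi_1,\Phi_2\in C_c^\infty(X)$ and $O=O(\Phi_1,\Phi_2)$. Then $\langle\Pi(g)[\Phi_1],[\Phi_2]\rangle=\kappa_O(g)$ on the big cell.
\end{lem}

\begin{proof}
The element $n(b)$ multiplies $\phi(a)$ by $\psi(ba^\ep)$. The kernel of $\Pi(t(z))\W$ at $(a'x',ax)$ depends only on $z$ and $aa'\xi(x,x')$. Integrating over $x$ and $x'$ first produces \eqref{eq:Tinv} at $zaa'$. In type T the interchange is justified because the Fourier transform in $u$ is an operator on $L^2(F)$, and the other integrals have compact support.
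\end{proof}

An operator on $L^2(\Omega)$ which commutes with $N$ and $T$ decomposes along the fibres of $Q$, and is given on $\U X$ by a single operator on $L^2(X)$. Apply this to the central projections of $\Pi$. We obtain a projection-valued measure $\E$ on the unitary dual of $G_X$, acting on $L^2(X)$ and commuting with $G$. The central projection attached to a Borel set $S$ sends $[\Phi]$ to $[\E(S)\Phi]$.

\begin{prop}\label{prop:spec}
The map $O\mapsto(\B_\sigma(O))_\sigma$ is an isometry from $\Sm$ into $L^2(\mu)$. For every Borel set $S$,
\[
\langle\E(S)\Phi_1,\Phi_2\rangle=\int_S\B_\sigma^X(\Phi_1,\Phi_2)\,d\mu(\sigma).
\]
\end{prop}

\begin{proof}
Let $p_\sigma$ be the orthogonal projection onto $\mathbb C\phi_\sigma$. For $O\in C_c^\infty(F^\times)$ the function $\kappa_O$ is integrable, and its left and right $N$-spectra come from $\U$. So \eqref{eq:pars} and \eqref{eq:kernel} give $\sigma(\overline{\kappa_O})=\overline{\B_\sigma(O)}\,p_\sigma$. The Plancherel formula for $G_X$ now gives the isometry, together with
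\begin{equation}\label{eq:planch}
\int h(g)\kappa_O(g)\,dg=\int\tr(\sigma(h)p_\sigma)\,\B_\sigma(O)\,d\mu(\sigma),\qquad h\in C_c(G_X).
\end{equation}
Both statements extend to $O\in\Sm$ by cutting off, using \eqref{eq:Obound} and \eqref{eq:kernel}.

Take $O=O(\Phi_1,\Phi_2)$. By Lemma \ref{lem:coef} and the central decomposition of $\Pi$, the left side of \eqref{eq:planch} is $\int\tr(\sigma(h)A_\sigma)\,d\nu(\sigma)$. Here $\nu$ is a positive measure, the $A_\sigma$ are of trace class with $\nu$-integrable trace norm, and $\int_S\tr A_\sigma\,d\nu=\langle\E(S)\Phi_1,\Phi_2\rangle$. Replacing $h$ by its left translates, we see that the operator-valued measures
\[
\sigma(h)A_\sigma\,d\nu\qquad\text{and}\qquad\sigma(h)p_\sigma\,\B_\sigma(O)\,d\mu
\]
have the same Fourier--Stieltjes transform. Both have finite total variation, the second by the Cauchy--Schwarz inequality. As $G_X$ is of type I, they are equal. Let $h$ run through a countable approximate identity, and take traces.
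\end{proof}

\subsection{Principal series}

Let $I(\chi)$ be the representation of $G_X$ obtained by normalised induction from $t(a)\mapsto\chi(a)$.

\begin{prop}\label{prop:ps}
Let $\chi$ be unitary, and let $\sigma$ be the $\psi$-generic constituent of $I(\chi)$. There is a $G$-map $\alpha_\chi:C_c^\infty(X)\to I_P(\chi)$ such that
\[
\B_\sigma^X(\Phi_1,\Phi_2)=\langle\alpha_\chi\Phi_1,\alpha_\chi\Phi_2\rangle .
\]
\end{prop}

\begin{proof}
Put $O=O(\Phi_1,\Phi_2)$. By \eqref{eq:pars} and \eqref{eq:kernel},
\[
\B_\sigma(O)=\int\kappa_O(g)\overline{\langle\sigma(g)\phi_\sigma,\phi_\sigma\rangle}\,dg .
\]
View $\phi_\sigma$ as a function in $I(\chi)$, and put $\beta(b)=\phi_\sigma(wn(b))$. The Fourier transform of $\beta$ is the Kirillov function times a character, so $\beta$ is a Schwartz function. Write the inner product of $I(\chi)$ as an integral over $wN$ and unfold. We get
\begin{equation}\label{eq:unfold}
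\B_\sigma(O)=|\ep|^2\int\langle\Pi(n(y)t(z))f_{1,b},f_{2,b'}\rangle\,\bar\chi(z)|z|^{-\ep/2}\,\overline{\beta(b)}\beta(b')\,dy\,d^\times z\,db\,db',
\end{equation}
where $f_{i,b}=\W\,\Pi(n(b))[\Phi_i]$.

This integral converges absolutely, which justifies the unfolding. To see this, put $Z=|z|^\ep$. By \eqref{eq:decay} the inner product is $\ll\min(Z,Z^{-1})^{3/4}$, with a constant growing polynomially in $b$ and $b'$. It is also a value of $\kappa_O$ on $Nt(z')wN$, where $|z'|^\ep=Z|y|^{-2}$. So it is $\ll(Z|y|^{-2})^{3/4}$ by \eqref{eq:Obound}. Its integral over $y$ is therefore $\ll\min(Z^{3/4},Z^{1/4})$, which is integrable against $Z^{-1/2}d^\times z$.

Put $f_i=\int\overline{\beta(b)}f_{i,b}\,db$. This lies in $\W C_c^\infty(\Omega)$ and depends $G$-equivariantly on $\Phi_i$. For fixed $z$, consider the integrals of $(\Pi(t(z))f_1)\bar f_2$ over the fibres of $Q$. By \eqref{eq:decay} and homogeneity, the shell $\|\omega\|\asymp R$ contributes $O(R^{\ep/2}(1+R)^{-A})$, uniformly in the fibre. So the fibre integral is a continuous function on $F$. By Fourier inversion, the integral over $y$ in \eqref{eq:unfold} is its value at $0$. Thus
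\[
\B_\sigma(O)=|\ep|^2\int_{F^\times}\int_{\Omega_0}f_1(z\omega)\overline{f_2(\omega)}\,\bar\chi(z)|z|^{(e-\ep)/2}\,\frac{d\omega}{dQ}\,d^\times z ,
\]
and this converges absolutely by \eqref{eq:decay}. We take $\alpha_\chi\Phi_i(\omega)=|\ep|\int f_i(z\omega)\bar\chi(z)|z|^{(e-\ep)/2}d^\times z$.
\end{proof}

\subsection{Discrete series}

For $\sigma$ in the discrete series put $\pi_\sigma=\E(\{\sigma\})L^2(X)$.

\begin{prop}\label{prop:real}
Let $F=\mathbb R$, and let $\sigma$ be a $\psi$-generic discrete series which is a subquotient of $I(\chi)$. Then $\pi_\sigma$ has finite length, and it has the infinitesimal character of $I_P(\chi)$.
\end{prop}

\begin{proof}
Write $\psi(x)=\exp(i\ell x)$ and $\theta=\ep^{-1}z\,d/dz$. The Casimir element acts on orbital integrals by $D=\theta(\theta-1)+\ell^2z^\ep$. If $c_\sigma$ is its eigenvalue on $\sigma$, then $\B_\sigma(DO)=c_\sigma\B_\sigma(O)$ on $\Sm$. On $\Sst$ this follows from \eqref{eq:bessel}. For $O$ supported near $0$ it follows by integration by parts, since the bounds near $0$ in \eqref{eq:Obound} and \eqref{eq:kernel} also hold for the $\theta$-derivatives.

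Let $\Delta$ be the Laplacian of $X$, scaled and shifted so that its radial part is
\[
\tfrac{e}{2\ep}\big(\tfrac e{2\ep}-1\big)+
\begin{cases}
\xi(\xi-1)\partial_\xi^2+(e\xi-\tfrac d2)\partial_\xi&\text{in type T},\\
\tfrac14\big((\xi^2-4)\partial_\xi^2+(e-1)\xi\partial_\xi\big)&\text{in type G}.
\end{cases}
\]
Passing this operator through \eqref{eq:Tinv} gives $O(\Delta\Phi_1,\Phi_2)=D\,O(\Phi_1,\Phi_2)$. In type T the computation is made on $u\ne0$, so it leaves an error of $|z|^{s_2+1/2}$ times a polynomial. This error vanishes by \eqref{eq:Obound}. Hence $\B^X_\sigma(\Delta\Phi_1,\Phi_2)=c_\sigma\B^X_\sigma(\Phi_1,\Phi_2)$ for every tempered $\sigma$.

The invariants of $H$ on the tangent space are generated by the quadratic form. So each central element of $U(\mathfrak g)$ acts on $C_c^\infty(X)$ by a polynomial $p(\Delta)$, and on $\pi_\sigma$ by $p(c_\sigma)$. By Proposition \ref{prop:ps} it acts on $I_P(\chi)$ by $p(c_{I(\chi)})$ for unitary $\chi$; here $\alpha_\chi\neq0$ by Theorem \ref{thm:S}. Both scalars are polynomial in the exponent of $\chi$, so they agree for all $\chi$. Finally, only finitely many irreducible representations have a given infinitesimal character, and each has finite multiplicity in $C^\infty(X)$ by \cite{KO}.
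\end{proof}

Now let $F$ be $p$-adic, and let $\V$ be the span of the spaces $\Pi(g)C_c^\infty(\Omega)$, $g\in G_X$. By Lemma \ref{lem:decay} and the Bruhat decomposition, its elements are locally constant on $\Omega$ and have bounded support. So each is fixed by open subgroups of $N$ and of $wNw^{-1}$, and $\V$ is a smooth representation of $G_X\times G$.

Let $\mathfrak Z$ be the Bernstein centre of $G_X$. For $\zeta\in\mathfrak Z$ and $\Phi\in C_c^\infty(X)$ we have $\zeta[\Phi]=[\zeta\Phi]$, where $\zeta\Phi=\int\zeta(\sigma)\,d\E(\sigma)\Phi$. Since $\zeta[\Phi]\in\V$ and $X$ is closed in the ambient vector space, $\zeta\Phi$ lies in $C_c^\infty(X)$. Thus $\mathfrak Z$ acts on $C_c^\infty(X)$, commuting with $G$.

\begin{prop}\label{prop:padic}
Let $F$ be $p$-adic and let $\sigma$ be a $\psi$-generic discrete series. Then $\pi_\sigma$ has finite length. If $\sigma$ is supercuspidal, the smooth vectors of $\pi_\sigma$ are compactly supported on $X$. For all but finitely many supercuspidal $\sigma$, the representation $\pi_\sigma$ is irreducible.
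\end{prop}

\begin{proof}
Let $\mathfrak Z$ act on $\mathcal M=C_c^\infty(X\times X)_G$ through the first variable. Let $\mathcal K$ be the kernel of the surjection $\T^{-1}\xi_*:\mathcal M\to\Sm$.

We claim that $\mathcal K$ is finite-dimensional. Localise $\mathcal M$ along $\xi$; the stalks are the coinvariants of the fibres. A regular fibre of $\xi(x,\cdot)$ is a sphere in the tangent representation of $H$. Now $G(F)$ is transitive on $X(F)$, and $H(F)$ is transitive on such spheres. This is linear algebra or Witt's theorem for the classical families, and in the other families it holds because the stabilisers are simply connected. So $\mathcal K$ is supported at the two singular values of $\xi$. The singular fibres consist of finitely many orbits, and the claim follows.

By Proposition \ref{prop:spec}, $\mathcal K$ is stable under $\mathfrak Z$. The induced action on $\Sm$ is characterised by $\B_\sigma(\zeta O)=\zeta(\sigma)\B_\sigma(O)$ for almost all $\sigma$. By \eqref{eq:bessel}, the subspace $\Sst$ is then a quotient of the $\mathfrak Z$-module $C_c^\infty(N,\psi\backslash G_X)_{N,\psi}$. It has codimension at most $2$ in $\Sm$.

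Let $\mathfrak m\subset\mathfrak Z$ be the maximal ideal of $\sigma$. The Bernstein components of $C_c^\infty(N,\psi\backslash G_X)$ are finitely generated \cite{BH}. So this representation has finite length modulo $\mathfrak m$, and $\Sst/\mathfrak m\Sst$ is finite-dimensional. Hence so is $\mathcal M/\mathfrak m\mathcal M$. An operator $A\in\mathrm{End}_G(\pi_\sigma)$ is determined by the functional $\langle A\,\E(\{\sigma\})\Phi_1,\Phi_2\rangle$ on this space. So the commutant of $\pi_\sigma$ is finite-dimensional, and $\pi_\sigma$ has finite length.

If $\sigma$ is supercuspidal, then $\E(\{\sigma\})$ is given by an idempotent $1_\sigma\in\mathfrak Z$. The space $1_\sigma C_c^\infty(X)$ is dense in the admissible representation $\pi_\sigma$, so it is the space of all smooth vectors. Moreover $\mathcal M/\mathfrak m\mathcal M=1_\sigma\mathcal M$, and $\B_\sigma$ is injective on $1_\sigma\Sm$. So $\pi_\sigma$ is irreducible unless $1_\sigma\mathcal K\ne0$, which happens for only finitely many $\sigma$.
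\end{proof}

We can now prove the main theorem.

\begin{thm}\label{thm:main}
Let $X$ be any variety of Section \ref{ss:var}, over any local field of characteristic $0$.
\begin{enumerate}
\item For every tempered $\psi$-generic representation $\sigma$ of $G_X$, there are a nonzero unitary representation $\pi_\sigma$ of $G$ of finite length and a $G$-map $\alpha_\sigma:C_c^\infty(X)\to\pi_\sigma$ with dense image, such that
\[
\B_\sigma\big(\T^{-1}\xi_*(\Phi_1\otimes\overline{\Phi_2}\,dx\,dx')\big)=\langle\alpha_\sigma\Phi_1,\alpha_\sigma\Phi_2\rangle .
\]
\item The maps $\alpha_\sigma$ define a unitary isomorphism $L^2(X)\cong\int^\oplus\pi_\sigma\,d\mu(\sigma)$, where the integral is over the tempered $\psi$-generic representations.
\end{enumerate}
\end{thm}

\begin{proof}
A tempered $\sigma$ is either a constituent of a unitary $I(\chi)$ or a discrete series. In the first case take $\alpha_\sigma=\alpha_\chi$, and let $\pi_\sigma$ be the closure of its image. In the second take $\alpha_\sigma=\mu(\{\sigma\})^{-1/2}\E(\{\sigma\})$. Propositions \ref{prop:spec}--\ref{prop:padic} give the identity and the finite length. Since $j_\sigma\ne0$ and $\Sm\supset C_c^\infty(F^\times)$, Theorem \ref{thm:S} shows that $\pi_\sigma\ne0$.

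By Proposition \ref{prop:spec}, the $\alpha_\sigma$ define an isometry $\alpha$ into the direct integral, and $\alpha^*1_S\alpha=\E(S)$. As $\E(S)$ is a projection, the image of $\alpha$ is stable under every $1_S$. It contains a countable family which is dense in every fibre, so it is the whole space.
\end{proof}

\begin{rem}
For $\Spin_9\backslash F_4$ over a $p$-adic field, \eqref{eq:Tinv} at $z=1/a$ is the formula of \cite[Theorem 3.5]{LW}. By \cite{LW}, the representation $\pi_\sigma$ is then the exceptional theta lift of $\sigma$, which is irreducible by \cite{KS}.
\end{rem}

\section{The lifts of $p$-adic discrete series}\label{sec:lift}

Let $F$ be $p$-adic. In type T we use the following notation. Take $P$ to be the stabiliser of the line spanned by the linear form $r$. Let $L$ be the Levi subgroup which also stabilises the line through the point $(1,0,0)$ of $\Omega^\circ$, and choose a maximal split torus of $L$. The highest weight $\gamma$ of $J_0$ is a root of $G$. Let $S_0=(\ker\gamma)^\circ$, and let $M$ be its centraliser. The adjoint group of $M$ is $\PGL_2$, so we may view $\sigma$ as a representation of $M$.

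A generic cocharacter $\lambda$ of $S_0$ defines a parabolic subgroup $P_\lambda=MU_\lambda$. Let $\rho$ be the positive character of $M$ given on $S_0$ by half the sum of the roots of $L$ which are positive on $\lambda$. The Arthur $\SL_2$ of $X$ is principal in $L^\vee$. So the Langlands parameter predicted by \cite{SV} for the lift of $\sigma$ is that of $\sigma\otimes\rho$.

\begin{thm}\label{thm:lift}
Let $\sigma$ be a $\psi$-generic discrete series of $G_X$.
\begin{enumerate}
\item In type G, $\pi_\sigma$ is the restriction to $G$ of the theta lift of $\sigma$ to $\mathrm O(V)$.
\item In type T, let $\sigma=\St\otimes\eta$, and assume that $m>1$ or $\eta\ne1$. Then $\pi_\sigma$ is a quotient of $I_P(\eta|\cdot|^{1/2})$.
\item In type T, assume that $\sigma$ is supercuspidal, or that $m=1$ and $\sigma=\St$. Then there is a nonzero $G$-map $\pi_\sigma\to\Ind_{P_\lambda}^G(\sigma\otimes\rho^{-1})$, where the induction is normalised.
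\end{enumerate}
\end{thm}

We may choose $\lambda$ so that $\rho$ lies in the closed chamber of $P_\lambda$. Then (3) says that $\pi_\sigma$ contains a Langlands subrepresentation with the predicted parameter.

\begin{proof}
The $\sigma$-isotypic part of $L^2(\Omega)$ is $\sigma\otimes\pi_\sigma$. In type G this gives (1), by Howe duality \cite{GT}.

For (2) we use Jacquet modules, as in \cite{Sa,KS}. There is an exact sequence
\begin{equation}\label{eq:jac}
0\to C_c^\infty(\Omega_0)\to\V_N\to\V/C_c^\infty(\Omega)\to0 .
\end{equation}
By Lemma \ref{lem:decay}, the generalised eigenvalues of $t(a)$ on the last term are $|a|^{s_1+1/2}$ and $|a|^{s_2+1/2}$. Under the assumption of (2), neither equals $\sigma_N=\eta|\cdot|$. So $C_c^\infty(\Omega_0)$ maps onto $\sigma_N\otimes\pi_\sigma$, which proves (2).

We prove (3) in four steps.

\emph{Step 1: a constant term.} The torus $S_0$ fixes $r$. By \eqref{eq:chart} it acts linearly on $C$ and $Y$, compatibly with the product $Y\times C\to Y$. Its weights on the tangent space $\{\tr c=0\}\oplus Y$ of $G/P$ are the roots in the radical of $P$, and only $\gamma$ is trivial on $S_0$. So $\lambda$ gives decompositions by the sign of the weight,
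\[
C=C_0\oplus C_+\oplus C_-,\qquad Y=Y_+\oplus Y_-,\qquad C_0=F\times F .
\]
An element of $C_0\oplus C_+$ with component $(c_1,c_2)$ in $C_0$ acts on $Y_+$ with determinant $c_1^{p_1}c_2^{p_2}$. Number the factors so that $p_1\ge p_2$, and put $a_i=\frac d2-1+p_i$. For $f\in\V$ define
\begin{align*}
f^+(r,c_1,c_2)&=\int_{C_+\times Y_+}f\big(r,(c_1,c_2)+c_+,v_+\big)\,dc_+\,dv_+,\\
f^\dagger(r,\tau_1,\tau_2)&=\int f^+(r,c_1,c_2)\psi\big(r(\tau_1c_2+\tau_2c_1)\big)\,dc_1\,dc_2 .
\end{align*}
For fixed $r$ the integrands have compact support. The domain of the first integral is a fibre of $\omega\mapsto\lim_{t\to0}\lambda(t)\omega$. The group $U_\lambda$ acts on this affine space with Jacobian $1$, so $f\mapsto f^+$ is $U_\lambda$-invariant.

The centraliser of $\lambda$ in $\Aut(J)^\circ$ contains the image of $M$. It is generated by its Borel subgroup and by the exchange $\iota$ of the first two rows and columns. The Borel subgroup acts on $f^+$, up to positive constants, by the substitutions $(r/a,\ ac_1-b,\ ac_2+b)$. Since $\iota(r,c,v)=(r\Nm c,c^{-1},vc^{-1})$, we have
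\begin{equation}\label{eq:iota}
(\iota f)^+(r,c_1,c_2)=|c_1|^{a_1}|c_2|^{a_2}f^+(rc_1c_2,1/c_1,1/c_2).
\end{equation}
Also $f^\dagger=|r|^{d/2-1}\int_{C_+\times Y_+}\tilde f$. Integrating \eqref{eq:mixed} over $C_+\times Y_+$ therefore gives
\begin{equation}\label{eq:dagger}
(\Pi(w)f)^\dagger(r,\tau_1,\tau_2)=|\tau_1|^{a_1+1}|\tau_2|^{a_2+1}f^\dagger(r\tau_1\tau_2,-1/\tau_1,-1/\tau_2).
\end{equation}

\emph{Step 2: there is a $\sigma$-isotypic, $G$-stable submodule $\V_\sigma\subset\V$ on which $f^+$ is not always zero.} By \eqref{eq:dagger}, restricting $f^\dagger$ to $r(\tau_1-\tau_2)=1$ gives a $G_X$-map from $\V$ to the sections of an equivariant line bundle on $T\backslash G_X$. Its image contains all compactly supported sections, as one sees from $f\in C_c^\infty(\Omega^\circ)$ and their translates. A supercuspidal $\sigma$ has an equivariant functional for every character of $T$, so it occurs in this image. In that case we take $\V_\sigma=1_\sigma\V$.

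Let $m=1$ and $\sigma=\St$. The automorphism $(r,c)\mapsto(-r,-\bar c)$ acts by $-1$ on $J_0$, and commutes with $G_X\times G$. Let $\V_\sigma$ be the Iwahori component of the space of functions in $\V$ which are odd for it. In \eqref{eq:jac}, the element $t(-1)$ acts by $-1$ on the odd part of the first term, and $t(a)$ acts by $|a|$ on the odd part of the last. So $T$ acts by $|\cdot|$ on the Jacquet module of $\V_\sigma$. Being unitarisable, $\V_\sigma$ is then a multiple of $\St$. The line bundle is now trivial, and the automorphism acts on $T\backslash G_X$ as the Weyl element. There are nonzero odd Iwahori-invariant functions in $C_c^\infty(T\backslash G_X)$, because the Weyl element reverses the edges of the standard apartment. So $f^+\neq0$ for some $f\in\V_\sigma$.

\emph{Step 3: an estimate.} Put $\langle c\rangle=\max(1,|c|)$. Since $f$ has bounded support, $f^+$ vanishes unless $|r|\langle c_1\rangle\langle c_2\rangle\ll1$. We claim that
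\begin{equation}\label{eq:plus}
f^+\ll|r|^{-a_1-1/4}\qquad(f\in\V_\sigma).
\end{equation}
For $m=1$ this follows from \eqref{eq:decay}, since $\|\omega\|\gg|r|\max(1,\|c_+\|)$. If $\sigma$ is supercuspidal, then $f$ vanishes where $|Q|$ is small. So $|r|\gg1$ on the part of the support with $|c_1|,|c_2|\le1$, and $f^+$ is bounded there. Any other point can be moved into $|c_1|,|c_2|\ge1$ by a substitution with $a=1$ and $|b|\le1$. Then \eqref{eq:iota} gives $f^+\ll\langle c_1\rangle^{a_1}\langle c_2\rangle^{a_2}\ll|r|^{-a_1}$. This proves \eqref{eq:plus}, and it follows that $f^\dagger\ll|r|^{-a_1-3/2}$.

\emph{Step 4: the intertwining map.} For $f\in\V_\sigma$ put
\begin{align*}
\Lambda f\begin{pmatrix}1&\beta\\y&\alpha\end{pmatrix}
&=\int f^+(r,c_1,y)\,\psi\big(r(\alpha+\beta c_1)\big)\,|r|^{a_1+2}\,d^\times r\,dc_1\\
&=\int f^\dagger(r,\tau_1,\beta)\,\psi\big(r(\alpha-\tau_1y)\big)\,|r|^{a_1+3}\,d^\times r\,d\tau_1 .
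\end{align*}
By Step 3 the first integral converges absolutely, and so does the second over $|\tau_1|\le1$. For $\beta\neq0$, formula \eqref{eq:dagger} reduces the range $|\tau_1|>1$ to the same estimate for $\Pi(w)f$. The two integrals agree by Fourier inversion, and $\Lambda f=0$ only if $f^+=0$.

Extend $\Lambda f$ to a function on matrices which is homogeneous of degree $a_2-a_1-2$. In the first integral, \eqref{eq:iota} and the substitution $(r,c_1)\mapsto(rc_1y,1/c_1)$ show that $\iota$ exchanges the two rows. In the second, \eqref{eq:dagger} and the substitution $(r,\tau_1)\mapsto(r\tau_1\beta,-1/\tau_1)$ show that $\Pi(w)$ acts as right translation by $w$. The two Borel subgroups visibly act by left and right translations, up to positive constants.

Multiplying by $|\det|^{(a_1-a_2+2)/2}$, we obtain a nonzero $G_X\times M$-map
\[
(\V_\sigma)_{U_\lambda}\to C^\infty(\PGL_2)\otimes\nu_M
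\]
for some positive character $\nu_M$ of $M$. Its image consists of matrix coefficients of $\sigma\cong\sigma^\vee$. Now $\V_\sigma=\sigma\otimes\pi'$ for a summand $\pi'$ of $\pi_\sigma$, so we get a nonzero map $\pi'_{U_\lambda}\to\sigma\otimes\nu_M$.

On $S_0$, the character $\nu_M$ is the absolute value of the determinant on $C_+\oplus Y_+$. The reflection in $\gamma$ fixes $S_0$, and exchanges the roots in the radicals of $P$ and of its opposite. Hence $\delta_{P_\lambda}^{1/2}=\rho\,\nu_M$, and Frobenius reciprocity gives (3).
\end{proof}

\section{The fundamental lemma}\label{sec:FL}

Let $F$ be $p$-adic, with integers $\OO$, maximal ideal $\mathfrak p=\varpi\OO$ and residue field of order $q$. We allow $q$ to be even. Let $\psi$ have conductor $\OO$, and give $G$ and $X$ their standard smooth models over $\OO$. Put $K=G(\OO)$, $K_X=G_X(\OO)$ and $\Phi_0=1_{X(\OO)}$.

Let $W_X$ be the right $K_X$-invariant Whittaker function with $W_X(t(\varpi^n))=w_n$. Here $w_n=0$ for $n<0$, and for $n\ge0$
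\[
w_n=\sum_{i+j=n}\theta_1^i\theta_2^j,\quad\theta_l=q^{-s_l-1/2}\quad\text{(type T)},\qquad w_n=q^{-ne/2}\quad\text{(type G)}.
\]
By the Casselman--Shalika formula, $W_X$ is the generating function of $L_X/\zeta_F(s_1+s_2)$, respectively of $L_X/\zeta_F(e-2)$. So $O_{W_X}$ is a multiple of the basic vector of \cite{Li}.

\begin{lem}\label{lem:count}
In type T, the volume of $X(\OO)$ is $v_m=\sum_{i=0}^mq^{-di/2}$. For $x_0\in X(\OO)$, the integral $\varphi_0(y)=\int_{X(\OO)}\psi(y\,\xi(x_0,x))\,dx$ equals $v_m$ if $|y|\le1$, and
\[
\varphi_0(y)=v_{m-1}|y|^{-d/2}+\psi(y)|y|^{-dm/2}\qquad\text{if }|y|>1 .
\]
\end{lem}

\begin{proof}
We use the model of $J$ with $\Gamma=1$. By the theorems of Lang and Hensel we may take $x_0=\diag(1,0,\dots,0)$. Since the trace is $1$, the set $X(\OO)$ is covered by the charts $x=uu^*/\Nm u$, where $u=(u_0,\dots,u_m)$ is integral, some $u_i=1$, and $\Nm u\in\OO^\times$. On these charts $dx=du$, by the last sentence on $dx$ in Section \ref{ss:meas}, and $\xi=\Nm u_0/\Nm u$.

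Let $\mathfrak n_l$ be the push-forward of the Haar measure on $\OO^l$ under a split quadratic form, for $l$ even. Its Fourier transform is $\max(1,|y|)^{-l/2}$. So it is invariant under $\OO^\times$, and has density $1-q^{-l/2}$ on the units.

Where $\xi$ is a unit we may take $u_0=1$. Then $1-\xi=t/(1+t)$ with $t=\Nm(u_1,\dots,u_m)$. This substitution preserves $|t|$ and the additive measure, so $1-\xi$ is distributed as $\mathfrak n_{dm}$ restricted to $\OO\smallsetminus(1+\mathfrak p)$. Where $\xi\in\mathfrak p$, the vector $(u_1,\dots,u_m)$ defines an integral point of the variety with parameter $m-1$. Moreover $\xi=t/(t+\text{unit})$ with $t=\Nm u_0\in\mathfrak p$. So there $\xi$ is distributed as $v_{m-1}\mathfrak n_d$.

By induction $v_{m-1}(1-q^{-d/2})=1-q^{-dm/2}$. The distribution of $\xi$ is therefore
\[
v_{m-1}\mathfrak n_d+\mathfrak n_{dm}(1-\cdot)-(1-q^{-dm/2})1_\OO .
\]
Taking the Fourier transform proves both assertions.
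\end{proof}

\begin{prop}\label{prop:unit}
We have $O(\Phi_0,\Phi_0)=|\ep|\vol(X(\OO))\,O_{W_X}$.
\end{prop}

\begin{proof}
For $K_X$-invariant $W$, the Iwasawa decomposition gives
\begin{equation}\label{eq:OW}
O_W(z)=W(t(z))+\int_{|b|>1}W\big(t(zb^{-2/\ep})\big)\,\psi(-b-z^\ep/b)\,db .
\end{equation}
In type G, for $x_0\in X(\OO)$ we have
\[
\int_{X(\OO)}\psi(-z\xi(x_0,x))\,dx=|2|\int_F\psi(-b)\int_{V(\OO)}\psi\big(bQ(v)-z\xi(x_0,v)\big)\,dv\,db .
\]
The inner integral is $1_\OO(z)$ if $|b|\le1$, and $|b|^{-e/2}\psi(-z^2/b)1_\OO(z/b)$ if $|b|>1$. Multiplying by $|z|^{e/2}$ gives $|2|$ times \eqref{eq:OW} for $W_X$.

In type T, formula \eqref{eq:Tinv} and Lemma \ref{lem:count} give $O(\Phi_0,\Phi_0)=v_m(I_1+I_2+I_3)$, where $k=d(m-1)$ and
\begin{gather*}
I_1=v_m|z|^{e/2}\int_{|b|\ge|z|}|b|^{-d/2}\psi(b)\,db,\qquad
I_2=v_{m-1}|z|^{k/4}\int_{|b|<|z|}\psi(b)\,db,\\
I_3=|z|^{-k/4}\int_{|b|<|z|}|b|^{k/2}\psi(b+z/b)\,db .
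\end{gather*}
On a shell with $|b|\neq|z/b|$, an isometric change of variable removes the smaller term from $\psi(b+z/b)$. Such a shell contributes nothing if the larger term has absolute value at least $q^2$. We also use the identities
\[
v_m-v_{m-1}=q^{-dm/2}=q\theta_1\theta_2,\qquad v_m(1-q^{-d/2})=1-\theta_1^2 .
\]

If $|z|\ge q^2$, then $I_1=I_2=0$. Both $I_3$ and \eqref{eq:OW} equal $\int_{|b|^2=|z|}\psi(b+z/b)\,db$.

If $|z|=q$, then $I_1+I_2=-\theta_1$ and $I_3=-\theta_2$, while \eqref{eq:OW} equals $-w_1$.

If $|z|=q^{-n}\le1$, then \eqref{eq:OW} equals $w_n-w_{n+2}$. On the other side,
\[
I_1=v_m\big((1-q^{-1})w_n-q^{-d/2}\theta_1^n\big)=v_m\big((1-q^{-d/2})w_n-q^{-1}\theta_2^n\big),
\]
and $I_2=v_{m-1}q^{-1}\theta_2^n$, $I_3=-\theta_2^{n+2}$. The sum is $(1-\theta_1^2)w_n-\theta_1\theta_2^{n+1}-\theta_2^{n+2}=w_n-w_{n+2}$.
\end{proof}

Let $h\mapsto h_X$ be the homomorphism $\mathcal H(G,K)\to\mathcal H(G_X,K_X)$ dual to $G_X^\vee\times\SL_2\to G^\vee$. It is characterised by the fact that, for unramified $\chi$, the operators $h$ on $I_P(\chi)^K$ and $h_X$ on $I(\chi)^{K_X}$ are the same scalar $\hat h(\chi)$.

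\begin{thm}\label{thm:FL}
For every variety $X$ of Section \ref{ss:var}, every $p$-adic field $F$ and every $h\in\mathcal H(G,K)$,
\[
\T^{-1}\xi_*\big(h\Phi_0\otimes\Phi_0\,dx\,dx'\big)=|\ep|\vol(X(\OO))\,O_{h_XW_X}.
\]
\end{thm}

\begin{proof}
Both sides lie in $\Sm$; for the right side this follows from \eqref{eq:OW}. By Proposition \ref{prop:spec} it suffices to compare their images under $\B_\sigma$, for tempered $\psi$-generic $\sigma$.

Formula \eqref{eq:bessel} extends to $W_X$ and $h_XW_X$. Indeed, by \eqref{eq:OW}, the function supported on $Nt(\varpi^n)K_X$ with value $1$ at $t(\varpi^n)$, for $n\geq1$, has orbital integral bounded by $1$ and supported on $|z|\asymp q^{-n}$. So we may sum over $n$, by \eqref{eq:kernel}. It follows that $\B_\sigma(O_{h_XW_X})$ is zero if $\sigma$ is ramified, and equals $\hat h(\chi)\B_\sigma(O_{W_X})$ if $\sigma\subset I(\chi)$ is unramified.

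If $\sigma$ is ramified, Proposition \ref{prop:unit} now gives $\|\alpha_\sigma\Phi_0\|^2=0$. Hence $\B_\sigma^X(h\Phi_0,\Phi_0)=0$ by Theorem \ref{thm:main}. If $\sigma\subset I(\chi)$ is unramified, then $\alpha_\chi\Phi_0\in I_P(\chi)^K$. So Propositions \ref{prop:ps} and \ref{prop:unit} give
\[
\B^X_\sigma(h\Phi_0,\Phi_0)=\hat h(\chi)\,\B^X_\sigma(\Phi_0,\Phi_0)=|\ep|\vol(X(\OO))\,\hat h(\chi)\,\B_\sigma(O_{W_X}).\qedhere
\]
\end{proof}

\begin{thebibliography}{GGu}

\bibitem[Ba]{Ba} E. M. Baruch, \emph{On Bessel distributions of $\GL_2$ over a $p$-adic field}, J. Number Theory 67 (1997).

\bibitem[BM]{BM} E. M. Baruch and Z. Mao, \emph{Bessel identities in the Waldspurger correspondence over the real numbers}, Israel J. Math. 145 (2005).

\bibitem[BH]{BH} C. Bushnell and G. Henniart, \emph{Generalized Whittaker models and the Bernstein center}, Amer. J. Math. 125 (2003).

\bibitem[CQ]{CQ} J. Chai and Z. Qi, \emph{Bessel identities in the Waldspurger correspondence over the complex numbers}, Israel J. Math. 235 (2020).

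\bibitem[FL]{FL} J. Frahm and Q. Labriet, \emph{Exceptional theta correspondences via Plancherel formulas for rank one symmetric spaces}, arXiv:2603.11401.

\bibitem[GGo]{GGo} W. T. Gan and R. Gomez, \emph{A conjecture of Sakellaridis--Venkatesh on the unitary spectrum of spherical varieties}, Progr. Math. 257 (2014).

\bibitem[GGu]{GGu} W. T. Gan and N. Gurevich, preprint (2025); the formula is reproduced in \cite[Section 2.4.1]{LW}.

\bibitem[GT]{GT} W. T. Gan and S. Takeda, \emph{A proof of the Howe duality conjecture}, J. Amer. Math. Soc. 29 (2016).

\bibitem[GW]{GW} W. T. Gan and X. Wan, \emph{Relative character identities and theta correspondence}, arXiv:1905.13502.

\bibitem[GK]{GK} N. Gurevich and D. Kazhdan, \emph{Fourier transform on a cone and the minimal representation of even orthogonal group}, Israel J. Math. 266 (2025).

\bibitem[KS]{KS} E. Karasiewicz and G. Savin, \emph{The dual pair $\Aut(C)\times F_4$ ($p$-adic case)}, arXiv:2312.02853.

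\bibitem[KM]{KM} T. Kobayashi and G. Mano, \emph{The Schr\"odinger model for the minimal representation of the indefinite orthogonal group $\mathrm O(p,q)$}, Mem. Amer. Math. Soc. 213 (2011).

\bibitem[KO]{KO} T. Kobayashi and T. Oshima, \emph{Finite multiplicity theorems for induction and restriction}, Adv. Math. 248 (2013).

\bibitem[LW]{LW} N. H. Le and B. P. J. Wang, \emph{Transfer using Fourier transform and minimal representation of $E_7$}, arXiv:2507.18329.

\bibitem[Li]{Li} Z. Li, \emph{Fundamental lemma for rank one spherical varieties of classical types}, arXiv:2511.05377.

\bibitem[Qi]{Qi} Z. Qi, \emph{Theory of fundamental Bessel functions of high rank}, Mem. Amer. Math. Soc. 267 (2020).

\bibitem[S17]{S17} Y. Sakellaridis, \emph{Plancherel decomposition of Howe duality and Euler factorization of automorphic functionals}, Progr. Math. 323 (2017).

\bibitem[S21]{S21} Y. Sakellaridis, \emph{Functorial transfer between relative trace formulas in rank one}, Duke Math. J. 170 (2021); arXiv:1808.09358.

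\bibitem[SV]{SV} Y. Sakellaridis and A. Venkatesh, \emph{Periods and harmonic analysis on spherical varieties}, Ast\'erisque 396 (2017).

\bibitem[Sa]{Sa} G. Savin, \emph{Dual pair $G_J\times\PGL_2$; $G_J$ is the automorphism group of the Jordan algebra $J$}, Invent. Math. 118 (1994).

\bibitem[So]{So} D. Soudry, \emph{The $L$ and $\gamma$ factors for generic representations of $\mathrm{GSp}(4,k)\times\GL(2,k)$ over a local non-Archimedean field $k$}, Duke Math. J. 51 (1984).

\end{thebibliography}

\end{document}
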